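\documentclass[a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[round]{natbib}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Sharp asymptotics for distances in the Barabási--Albert graph}
\author{Claude}
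\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bollobás and Riordan proved that the Barabási--Albert graph with $n$ vertices and $m\geq2$ edges per vertex has diameter $(1+o(1))\log n/\log\log n$. We determine its diameter and its typical distance up to an additive constant. Let $\li$ be the logarithmic integral, $\lambda=1/\log\frac{m+1}{m-1}$ and $D(n)=\lambda^{-1}\li(\lambda\log n)-\log\log\log n$. With high probability, the diameter is $D(n)+2\log_m\log n+O(1)$. The distance between two uniform vertices is asymptotically distributed as $\lfloor D(n)+T+T'\rfloor$, where $T$ and $T'$ are i.i.d. The variable $T$ comes from a Kesten--Stigum-type theorem for the local limit, a multi-type branching process with infinite Perron value.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}\label{sec:intro}

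Distances in a sparse random graph are usually read off a branching process. In the classical models, this process has a finite Perron value $\varrho$, its $j$th generation has about $W\varrho^j$ individuals, and two uniform vertices lie at distance $\log_\varrho n$ up to tight fluctuations. The graph of \citet{BA} falls just outside this picture, since its Perron value diverges logarithmically. \citet{BR04} found the first-order asymptotics $\log n/\log\log n$ of its distances. As far as we know, no further term has been identified since, for the diameter or for the typical distance, and the order of the fluctuations has remained unknown. We determine both quantities up to an additive constant, and we find the asymptotic law of the typical distance.

Our use of a growing cap parallels the approach of \citet{AD} to Kesten--Stigum theory with infinitely many types. They bound the population from below by capping the offspring at a level that grows with the generation. Following \citet{LPP}, they decide whether an additive martingale is degenerate by means of a series along the spine. In their setting the cap is an auxiliary device. Here it determines the growth rate, and it must be tuned so that an analogous series in our second moment bound is on the verge of diverging. This condition produces the logarithmic integral in our results.

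The rest of this section presents the model and the three theorems. The caps, which we call barriers, are constructed in Section~\ref{sec:barriers}. Section~\ref{sec:tree} treats the branching process and Section~\ref{sec:typical} the typical distance. Section~\ref{sec:diam} applies these results to the diameter.

\subsection*{Notation}

We write $[n]=\{1,\dots,n\}$, $L=\log n$ and $(m)_p=m(m+1)\cdots(m+p-1)$. The \emph{height} of $v\in[n]$ is $x(v)=\log(n/v)$, so old vertices are high. The letters $c,C$ denote positive constants that may change from line to line, and $f\asymp g$ means $cg\leq f\leq Cg$. Unless stated otherwise, constants depend only on $m$. An event holds \emph{whp} if its probability tends to $1$ as $n\to\infty$. Throughout, $m\geq2$ is fixed and
\[
\lambda=\frac1{\log\frac{m+1}{m-1}},\qquad D(z)=\frac1\lambda\li(\lambda\log z)-\log\log\log z\quad(z\geq16),
\]
where $\li'(t)=1/\log t$. We set $D(z)=0$ for $z<16$.

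\subsection*{The model}

Vertices $1,2,\dots$ arrive in turn. Vertex $v$ brings $m$ edges $(v,1),\dots,(v,m)$, which are attached in this order, and degrees are updated after each edge. There are two standard versions of the rule.
\begin{itemize}
\item In the \emph{LCD model} of \citet{BR04}, vertex $1$ carries $m$ loops. For $v\geq2$, the edge $(v,i)$ goes to $u<v$ with probability $\deg(u)/(2m(v-1)+2i-1)$, and is a loop with the remaining probability.
\item In the \emph{sequential model} of \citet{BBCS}, vertex $1$ brings no edge and the edges of vertex $2$ go to $1$. For $v\geq3$, the edge $(v,i)$ goes to $u<v$ with probability $\deg(u)/(2m(v-2)+i-1)$.
\end{itemize}
We let $G_n$ be the graph on $[n]$ in either model. Distances ignore the orientation of edges, and $o,o'$ are independent uniform vertices. We use two known facts about $G_n$.

\begin{prop}[Conditionally independent edges]\label{prop:urn}
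Let $a_{u,i}=2(m(u-1)+i-1)$ in the LCD model and $a_{u,i}=m(2u-3)+i-1$ in the sequential model. Let $(E_{u,i})_{u\geq2,i\leq m}$ be independent standard exponential variables, generating a $\sigma$-algebra $\cE$. Put $\xi_u=\sum_iE_{u,i}/a_{u,i}$, $\psi_u=1-\e^{-\xi_u}$ and $\psi_1=1$. One can construct $G_n$ so that its edges are independent given $\cE$, and
\begin{equation}\label{eq:urn}
\PP\big((v,i)\text{ goes to }u\mid\cE\big)=\zeta_{v,i}\,\psi_u\prod_{u<t<v}(1-\psi_t),\qquad u<v,
\end{equation}
for some $\cE$-measurable $\zeta_{v,i}\in[1-\psi_v,1]$. The edge is a loop with probability $1-\zeta_{v,i}$.
\end{prop}

For the sequential model, this is the Pólya urn representation of \citet{BBCS}, see \citet[Theorem~5.10]{vdH}. There $\zeta_{v,i}=1$, and $1-\psi_u$ is a beta variable with parameters $m(2u-3)$ and $m$. For the LCD model, it is the description by pairings of points of $[0,1]$ in \citet{BR04}. There the right endpoints are the square roots of $mn$ uniform order statistics, whose successive ratios are independent, and each left endpoint is uniform to the left of its partner.

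The local limit of $G_n$ is the \emph{Pólya point tree}. Each of its particles has a height $x\geq0$ and a label $\sigma$. The root has label $\circ$ and a standard exponential height. A child at height $y$ of a particle at height $x$ has label $\sigma_{xy}$, equal to $\up$ if $y>x$ and to $\dn$ otherwise. Particles reproduce independently, and one of type $(x,\sigma)$ has two independent groups of children.
\begin{itemize}
\item It has $m-\mathbf 1_{\sigma=\dn}$ children whose heights exceed $x$ by independent exponential variables of mean $2$.
\item It has children on $(0,x)$ forming a Poisson process of random intensity $\frac12\Gamma\e^{(x-y)/2}dy$, where $\Gamma$ is a gamma variable with shape $m+\mathbf 1_{\sigma=\up}$ and rate $1$.
\end{itemize}
The mean intensity of its children is therefore
\begin{equation}\label{eq:mean}
\gamma(\sigma,\sigma_{xy})\,\e^{(x-y)/2}\,dy\quad\text{on }[0,\infty),\qquad \gamma(\up,\dn)=\frac{m+1}2,\quad\gamma(\dn,\up)=\frac{m-1}2,
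\end{equation}
with $\gamma=m/2$ in all other cases.

\begin{prop}[Local limit]\label{prop:local}
For each $R$, the empirical distribution of the balls of radius $R$ in $G_n$, with vertices marked by their heights, converges weakly in probability to the law of generations $0,\dots,R$ of the Pólya point tree.
\end{prop}

The limit was identified by \citet{BBCS}. For this form of the statement, covering both models, see \citet{GHHR} and \citet[Chapter~5]{vdH}.

\subsection*{Related works}

\citet{BR04} proved that $\diam(G_n)=(1+o(1))\log n/\log\log n$ whp in the LCD model. The typical distance has the same asymptotics \citep[Chapter~8]{vdH}. \citet{DMM17} found how the leading constant changes in related models whose degree tails carry logarithmic factors.

More is known when the degree exponent differs from $3$, its value here. For configuration models, the fluctuations of the typical distance are described by \citet{HHV} and \citet{HHZ}. For attachment proportional to $\deg+\delta$ with $\delta<0$, \citet{DMM12} found the typical distance, \citet{JK} proved tight fluctuations, and \citet{CGH} found the diameter to first order. For $\delta>0$, the first-order asymptotics are due to \citet{HZ} for the typical distance and to \citet{DGLZ} for the diameter. The latter authors expect the two quantities to differ by order $\log\log n$ in their regime.

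Several of our tools come from these works. Product formulas for subgraph probabilities go back to \citet{BR03}. A first moment with a step-dependent truncation is used by \citet{DMM12}, and second moments of path counts by \citet{HZ}. For the diameter, we adapt the minimally connected vertices of \citet{CGH} and the sprinkling argument of \citet{DGLZ}. The ratio $(m+1)/(m-1)$ also appears in the study of percolation on the LCD model by \citet{Rio}. Finally, Theorem~\ref{thm:tree} is close in spirit to the results of \citet{SB} on single-type processes with infinite mean.

\subsection*{Main results}

Let $N_j$ be the size of generation $j$ of the Pólya point tree, and set
\[
T_j=j-\tfrac12D(N_j^2).
\]
In the Kesten--Stigum theorem, the early generations leave their trace as a random factor. Here they leave it as a random delay.

\begin{theorem}[Growth of the local limit]\label{thm:tree}
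Almost surely, $T_j$ converges to a finite limit $T$. The law of $T$ has no atom.
\end{theorem}

For $v\in[n]$, let $N_R(v)$ be the number of vertices at distance $R$ from $v$ in $G_n$, and let $T_R(v)=R-\frac12D(N_R(v)^2)$.

\begin{theorem}[Typical distance]\label{thm:typical}
We have
\begin{equation}\label{eq:main}
\lim_{R\to\infty}\limsup_{n\to\infty}\ \PP\Big(\dist(o,o')\neq\big\lfloor D(n)+T_R(o)+T_R(o')\big\rfloor\Big)=0.
\end{equation}
Consequently, if $T'$ is an independent copy of $T$, then
\begin{equation}\label{eq:law}
\sup_k\Big|\frac{\#\{(u,v)\in[n]^2:\dist(u,v)\leq k\}}{n^2}-\PP\big(\lfloor D(n)+T+T'\rfloor\leq k\big)\Big|\longrightarrow0
\end{equation}
in probability. In particular, $\dist(o,o')-D(n)$ is tight.
\end{theorem}

\begin{theorem}[Diameter]\label{thm:diam}
There is a constant $C=C(m)$ such that whp
\[
\big|\diam(G_n)-D(n)-2\log_m\log n\big|\leq C.
\]
\end{theorem}

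\begin{remark}
Both distances thus have a full asymptotic expansion, which begins with
\[
\frac{\log n}{\log\log n}+(1-\log\lambda)\frac{\log n}{(\log\log n)^2}.
\]
We do not identify the bounded term in the diameter.
\end{remark}

\begin{remark}
Here is the heuristic behind $D$. Give weight $\e^{x/2}$ to a particle at height $x$. A generation of total weight $\e^{z}$ reaches heights of about $2z$, and the kernel~\eqref{eq:mean} restricted to $[0,\ell]$ has Perron value $\lambda\ell$. This suggests the recursion $z_j-z_{j-1}=\log(2\lambda z_j)$. The associated differential equation gives the logarithmic integral, and the discreteness of time gives the triple logarithm.
\end{remark}

\section{Barriers and the capped mean operator}\label{sec:barriers}

\subsection*{Two barriers}

For large $t$, put
\[
\Lambda(t)=\log(\lambda t),\qquad F(t)=\frac{\li(\lambda t)}{2\lambda}-\frac12\log\Lambda(t),\qquad F_\pm(t)=F(t)\pm\frac1{\Lambda(t)}.
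\]
Then $D(z)=2F(\log z)+o(1)$ and $F'(t)\sim1/(2\log t)$. Fix $y_0\geq2$ so large that the inverses $\ell^\pm$ of $F_\pm$ are defined, increasing and at least $2$ on $[y_0,\infty)$. Set $\ell^\pm(y)=\ell^\pm(y_0)$ for $y<y_0$. We have $\ell^\pm(y)\sim2y\log y$, and $\ell^+-\ell^-$ is bounded.

To a sequence $(\ell_j)$ in $[2,\infty)$ we associate
\[
P_j=\prod_{i=1}^j\lambda\ell_i,\qquad\eta_j=\frac{\e^{\ell_j/2}}{\lambda\ell_jP_j},\qquad\eps_j=1-\frac{\ell_{j-1}}{\ell_j}.
\]
Every factor $\lambda\ell_i$ exceeds $3/2$.

\begin{lem}\label{lem:barrier}
Let $\ell_j=\ell^\pm(y+j)$ for $j\geq0$. The following hold uniformly in $y\geq y_0$.
\begin{enumerate}[(i)]
\item $P_j\asymp\e^{(\ell_j-\ell_0)/2}\big(\log y/\log(y+j)\big)^{\pm1}$.
\item For the sign $+$, $\sum_{j\geq1}P_{j-1}\e^{-\ell_j/2}\leq C\e^{-\ell_0/2}$. For the sign $-$, $\sum_{j\geq1}\eta_j\leq C\e^{\ell_0/2}$.
\item $\sum_{j\geq1}(\eps_j^2+|\eps_{j+1}-\eps_j|)\leq C$.
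\end{enumerate}
\end{lem}

\begin{proof}
Let $j\geq1$, $t=\ell_j$, $\Delta=\ell_j-\ell_{j-1}$ and $\Lambda=\Lambda(t)$. We have
\[
F_\pm'(t)=\frac1{2\Lambda}\Big(1-\frac1t\mp\frac2{t\Lambda}\Big),\qquad F_\pm''(t)=-\frac1{2t\Lambda^2}+O\Big(\frac1{t^2\Lambda}\Big).
\]
Since $F_\pm(t)-F_\pm(t-\Delta)=1$, we get $\Delta=2\Lambda(1+O(1/t))$. Taylor's formula then gives $1=\Delta F_\pm'(t)+1/t+O(\Lambda/t^2)$, whence
\begin{equation}\label{eq:step}
\Delta/2=\log(\lambda t)\pm2/t+O(\Lambda^2/t^2).
\end{equation}
Moreover, $2/t=\log\Lambda(t)-\log\Lambda(t-\Delta)+O(\Lambda/t^2)$, while $\Lambda\asymp\log(y+j)$ and $\Lambda/t\asymp1/(y+j)$. Summing~\eqref{eq:step} proves~(i). Point~(ii) follows from~(i), because $\sum_{j\geq1}1/(\ell_j\log(y+j))\leq C/\log y$. Finally, $\eps_j=2\Lambda(t)/t+O(t^{-2})$, and $\Lambda(t)/t$ is decreasing for large $t$. This gives~(iii).
\end{proof}

The \emph{upper} and \emph{lower barriers} with \emph{delay} $s\in\mathbb R$ and integer \emph{floor} $A\geq2$ are the sequences
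\[
\ell_j=A\vee\ell^+(j+1-s)\qquad\text{and}\qquad\ell_j=A\vee\ell^-(j+1-s),\qquad j\geq0.
\]
They will bound the growth from above and from below, respectively. By Lemma~\ref{lem:barrier}, with constants depending on $s$ and $A$,
\begin{align}
\textstyle\sum_jP_{j-1}\e^{-\ell_j/2}<\infty,\quad P_j&\leq C\e^{\ell_j/2}&&\text{for an upper barrier,}\label{eq:upper}\\
\textstyle\sum_j\eta_j<\infty,\quad P_j&\geq c\,\e^{\ell_j/2}&&\text{for a lower barrier.}\label{eq:lower}
\end{align}
In both cases $2\log P_j=\ell_j+O(\log\log j)$. Since $F'(t)\sim1/(2\log t)$, it follows that
\begin{align}
F\big(2\log P_{j-1}+O(1)\big)&=j-s+o(1)&&\text{as }j\to\infty,\label{eq:clock}\\
P_j&=\sqrt n\,L^{\,j+1-s-D(n)/2+o(1)}&&\text{if }j=D(n)/2+O(1).\label{eq:middle}
\end{align}

\subsection*{The capped operator}

Consider a finite or infinite nondecreasing sequence $\ell_1,\ell_2,\dots$ in $[2,\infty)$. With the convention $\eps_1=0$, put $\delta_j=\eps_j^2+|\eps_j-\eps_{j-1}|$. We call the sequence \emph{gentle} if $\sum_{j\geq2}\delta_j\leq C_0$. By Lemma~\ref{lem:barrier}(iii), we can fix $C_0=C_0(m)$ so that every string of consecutive terms of a barrier is gentle, even after taking its minimum with a constant at least $2$. Indeed, a floor or a ceiling adds only a bounded amount to the sum.

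Along a barrier, $\eps_j$ is of order $1/j$. An error of order $\eps_j$ at each step would change the coefficient of $\log\log\log n$ in $D(n)$. The next lemma shows that the error can be made summable.

\begin{lem}[Almost harmonic functions]\label{lem:operator}
For a gentle sequence, there are functions $f_j\asymp1$ on $[0,\ell_j]\times\{\up,\dn\}$ such that, for $j\geq2$ and $x\leq\ell_{j-1}$,
\begin{equation}\label{eq:harmonic}
\int_0^{\ell_j}\gamma(\sigma,\sigma_{xy})f_j(y,\sigma_{xy})\,dy=\lambda\ell_j\,f_{j-1}(x,\sigma)\,\e^{O(\delta_j)}.
\end{equation}
Consequently, uniformly in $p$, $x_0$ and $\sigma_0$, and with $\sigma_j=\sigma_{x_{j-1}x_j}$,
\begin{equation}\label{eq:integral}
\int_{[0,\ell_1]\times\dots\times[0,\ell_p]}\ \prod_{j=1}^p\gamma(\sigma_{j-1},\sigma_j)\,dx_1\cdots dx_p\asymp P_p.
\end{equation}
\end{lem}

\begin{proof}
For $x\in[0,1]$, define
\[
\cK f(x,\sigma)=\gamma(\sigma,\up)\int_x^1f(y,\up)\,dy+\gamma(\sigma,\dn)\int_0^xf(y,\dn)\,dy.
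\]
Let $\kappa=1/(2\lambda)$, so that $\tanh\kappa=1/m$. Put
\[
g_\up(x)=\sqrt{m+1}\,\sinh(\kappa(1-x)),\qquad g_\dn(x)=\sqrt{m-1}\,\sinh(\kappa x),
\]
and $h(\cdot,\up)=-g_\up'$, $h(\cdot,\dn)=g_\dn'$. The identity $\sqrt{m^2-1}\,\sinh(\kappa-z)=\cosh z-m\sinh z$ gives
\[
\cK h(x,\sigma)=\gamma(\sigma,\up)g_\up(x)+\gamma(\sigma,\dn)g_\dn(x)=\lambda h(x,\sigma).
\]
For $\eps\in[0,1]$, let $\varphi(x)=1-\eps\kappa^2x^2/2$, $h_\eps(\cdot,\up)=-(\varphi g_\up)'$ and $h_\eps(\cdot,\dn)=(\varphi g_\dn)'$. Since $g_\up(1)=g_\dn(0)=0$ and $g_\sigma''=\kappa^2g_\sigma$, we have
\[
\cK h_\eps=\lambda\varphi h,\qquad h_\eps=\varphi h-\eps x\,\partial_xh.
\]
As $\kappa<0.55$ and $|\partial_xh|\leq\kappa h/m$, this shows that $h_\eps\geq h/2$. By Taylor's formula,
\[
\cK h_\eps\big((1-\eps)x,\sigma\big)=\lambda h_\eps(x,\sigma)+O(\eps^2).
\]
Take $f_j(y,\sigma)=h_{\eps_j}(y/\ell_j,\sigma)$. The left-hand side of~\eqref{eq:harmonic} equals $\ell_j\,\cK h_{\eps_j}((1-\eps_j)x/\ell_{j-1},\sigma)$. Since $h_\eps$ is affine in $\eps$, \eqref{eq:harmonic} follows. For~\eqref{eq:integral}, insert the factor $f_p(x_p,\sigma_p)\asymp1$ and integrate $x_p,\dots,x_2$ in turn. The remaining integral over $x_1$ is of order $\ell_1$.
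\end{proof}

\section{Proof of Theorem~\ref{thm:tree}}\label{sec:tree}

Let $\cF_j$ be generated by generations $0,\dots,j$ of the tree and their types $(x_u,\sigma_u)$. Write $|u|$ for the generation of $u$, and let $Z_j=\sum_{|u|=j}\e^{x_u/2}$. Note that $Z_j\geq N_j\geq m^j$.

Given a barrier, we say that $u$ is \emph{kept} if $x_v\leq\ell_{|v|}$ for $v=u$ and for all ancestors $v$ of $u$. Let $\bar Z_j$ be the part of $Z_j$ due to kept particles. For $s\in\mathbb R$, define
\begin{align*}
U_s&=\{\text{some upper barrier with delay $s$ keeps every particle}\},\\
V_s&=\{\textstyle\inf_j\bar Z_j/P_j>0\text{ for some lower barrier with delay }s\}.
\end{align*}
Both events are increasing unions over the floor $A$.

\begin{lem}\label{lem:UV}
Almost surely, $\liminf T_j\geq s$ on $U_s$ and $\limsup T_j\leq s$ on $V_s$.
\end{lem}

\begin{proof}
Fix a lower barrier, and let
\begin{equation}\label{eq:W}
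W_j=\frac1{P_j}\sum_{|u|=j,\ u\text{ kept}}\e^{x_u/2}f_j(x_u,\sigma_u)\asymp\frac{\bar Z_j}{P_j},\qquad j\geq1.
\end{equation}
By~\eqref{eq:mean} and~\eqref{eq:harmonic}, $\EE[W_j\mid\cF_{j-1}]=W_{j-1}\e^{O(\delta_j)}$. Hence $W_j\exp(-C\sum_{i\leq j}\delta_i)$ is a nonnegative supermartingale. So $W_j$ converges almost surely, and $\EE\bar Z_j\leq CP_j$. Also by~\eqref{eq:mean},
\begin{equation}\label{eq:squares}
\EE\Big[\sum_{|u|=j,\ u\text{ kept}}\e^{x_u}\ \Big|\ \cF_{j-1}\Big]\leq C\bar Z_{j-1}\e^{\ell_j/2}.
\end{equation}

Let $\bar N_{j+1}$ count all children of the kept particles of generation $j$. The number of children of a particle at height $x$ has mean of order $\e^{x/2}$ and variance at most $C\e^x$. Therefore $\EE[\bar N_{j+1}\mid\cF_j]\asymp\bar Z_j$, and by~\eqref{eq:squares},
\[
\sum_{j\geq1}P_j^{-2}\,\EE\big[(\bar N_{j+1}-\EE[\bar N_{j+1}\mid\cF_j])^2\big]\leq C\sum_{j\geq1}\eta_j<\infty.
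\]
Thus, almost surely, $\bar N_{j+1}\geq c\bar Z_j-o(P_j)$ and $\bar N_{j+1}=O(P_j)$.

On $V_s$, we get $\liminf N_j/P_{j-1}>0$ for some lower barrier with delay $s$. Then~\eqref{eq:clock} gives $\limsup T_j\leq s$. On $U_s$, for every rational $s'<s$, some lower barrier with delay $s'$ keeps every particle, because $\ell^+(j+1-s)\leq\ell^-(j+1-s')$ for large $j$. For this barrier $N_j=\bar N_j=O(P_{j-1})$, so $\liminf T_j\geq s'$.
\end{proof}

\begin{lem}\label{lem:dichotomy}
Let $Y_j(s)=1\wedge\big(Z_j\e^{-\ell^+(j+1-s)/2}\big)$. Whenever $j+1-s\geq y_0$,
\[
\PP(U_s^c\mid\cF_j)\leq CY_j(s)\qquad\text{and}\qquad\PP(V_s\mid\cF_j)\geq cY_j(s),
\]
where the constants depend only on $m$.
\end{lem}

\begin{proof}
We condition on $\cF_j$ and count generations from $j$. We keep all particles of the starting generation, and impose the cap $\ell_i=\ell^\pm(j+1-s+i)$ on the $i$th following one. The notation $P_i,\eta_i,\bar Z_i,W_i$ now refers to this process. By~\eqref{eq:mean} and~\eqref{eq:integral}, $\EE\bar Z_i\asymp Z_jP_i$.

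Take the sign $+$. A particle at height $x$ has on average at most $C\e^{(x-\ell_i)/2}$ children above $\ell_i$. By Lemma~\ref{lem:barrier}(ii), some particle is discarded with probability at most
\[
CZ_j\sum_{i\geq1}P_{i-1}\e^{-\ell_i/2}\leq CZ_j\e^{-\ell_0/2}.
\]
If none is discarded, then $U_s$ holds: choose the floor above all heights in generations $0,\dots,j$.

Now take the sign $-$. By~\eqref{eq:integral}, a kept particle $u$ of generation $t\leq i$ contributes on average at most $C\e^{x_u/2}P_i/P_t$ to $\bar Z_i$. For any function $g\geq0$ of the type, the children $v,v'$ of one particle satisfy
\[
\EE\sum_{v\neq v'}g(v)g(v')\leq2\Big(\EE\sum_vg(v)\Big)^2,
\]
because $\EE\Gamma^2\leq2(\EE\Gamma)^2$. Sort the pairs in $\bar Z_i^2$ by their last common ancestor. Those whose lines are already distinct in generation $1$ contribute at most $CZ_j^2P_i^2$ to the mean. Using~\eqref{eq:squares} for the others, we obtain
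\[
\EE W_i^2\leq CZ_j^2+CZ_j\sum_{t\geq1}\eta_t\leq CZ_j\big(Z_j+\e^{\ell_0/2}\big).
\]
(Up to constants, $\sum_t\eta_t$ is the mean of the series $\sum_t\e^{x_t/2}/P_t$ along the spine.) As in Lemma~\ref{lem:UV}, $W_i$ converges to some $W$. By the $L^2$ bound, $\EE W\geq cZ_j$. Hence
\[
\PP(W>0)\geq\frac{(\EE W)^2}{\EE W^2}\geq\frac{cZ_j}{Z_j+\e^{\ell_0/2}}\geq cY_j(s),
\]
where we used that $\ell^+-\ell^-$ is bounded. On $\{W>0\}$, the event $V_s$ holds with a large floor, since changing finitely many terms of a barrier changes $P_i$ by a bounded factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
By Lemma~\ref{lem:dichotomy}, $\PP(V_s\mid\cF_j)\geq c\,\PP(U_s^c\mid\cF_j)$ for large $j$. Lévy's zero-one law gives $U_s^c\subset V_s$ almost surely. By Lemma~\ref{lem:UV}, no rational lies strictly between $\liminf T_j$ and $\limsup T_j$. So $T_j$ has a limit $T\in[-\infty,\infty]$, and for each $s$, almost surely,
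\begin{equation}\label{eq:inclusions}
\{T<s\}\subset U_s^c\subset V_s\subset\{T\leq s\}.
\end{equation}
As $s\to-\infty$, we have $\PP(T<s)\leq C\,\EE Y_0(s)\to0$. Taking $s=j+1-y_0$ and using $Z_j\geq1$, we find $\PP(T<\infty\mid\cF_j)\geq c$ for all $j$. Thus $T$ is almost surely finite.

Finally, let $s'<s<s''$. For large $j$, \eqref{eq:inclusions} and Lemma~\ref{lem:dichotomy} give
\[
\PP(T<s\mid\cF_j)\geq cY_j(s'),\qquad\PP(T\leq s\mid\cF_j)\leq CY_j(s'').
\]
Since $Y_j$ is continuous, $\PP(T<s\mid\cF_j)\geq c\,\PP(T\leq s\mid\cF_j)$. Letting $j\to\infty$ shows that $\PP(T=s)=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:typical}}\label{sec:typical}

From now on $n$ is large, and
\[
D=D(n),\qquad M=L^{20},\qquad\bar L=\log(n/M).
\]
Thus $x(v)\leq\bar L$ means $v\geq M$. For a barrier with delay $s$, let $j_n$ be the largest $j$ such that $\ell_j\leq\bar L$. Since $F(L)-F(\bar L)\to10$,
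\begin{equation}\label{eq:jn}
D/2-12\leq j_n+1-s\leq D/2-9.
\end{equation}
Primes indicate the same objects for a second barrier. Constants may now depend on the barriers and on $\eps$, but never on $n$ or $R$.

\subsection{Counting paths}

A triple $(v,i,u)$ with $u<v$ stands for the edge $(v,i)$ with target $u$. A set $H$ of triples is \emph{admissible} if no two share the same $(v,i)$. Any set $H$, admissible or not, is given the weight
\[
w(H)=\prod_u(m)_{p_u}\prod_{(v,i,u)\in H}\frac1{2m\sqrt{uv}},
\]
where $p_u$ is the number of triples of $H$ with target $u$. If $H$ and $H'$ are disjoint, then $w(H\cup H')\geq w(H)w(H')$. When degrees are bounded, the reverse inequality holds up to a constant factor for each common vertex. The next lemma is proved in the appendix.

\begin{lem}\label{lem:product}
Let $H$ be admissible, with at most $2L$ triples.
\begin{enumerate}[(i)]
\item If all its vertices are at least $M$, then $\PP(H\subset G_n)=(1+O(L^2/M))\,w(H)$.
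\item If at most $b$ triples have a target smaller than $M$, then $\PP(H\subset G_n)\leq C_b\,w(H)$.
\end{enumerate}
\end{lem}

A \emph{path} $\pi$ of length $k$ consists of distinct vertices $\pi_0,\dots,\pi_k$ and an admissible set of $k$ triples, one joining each pair of consecutive vertices.

\begin{lem}\label{lem:paths}
Let $1\leq k\leq L$. Let $b_1,\dots,b_{k-1}\leq\bar L$ be a gentle sequence followed by the reversal of one, either part being possibly empty. For $u\neq v$ in $[n]$, the paths of length $k$ from $u$ to $v$ with $x(\pi_j)\leq b_j$ for $0<j<k$ have total weight
\[
\asymp\ (uv)^{-1/2}\prod_{j=1}^{k-1}\lambda b_j.
\]
Those with an interior vertex in a given set of at most $2L$ vertices carry a fraction $O(L^2/M)$ of this weight.
\end{lem}

\begin{proof}
Fix the vertices, with heights $x_0,\dots,x_k$, and let $\sigma_j=\sigma_{x_{j-1}x_j}$. A vertex older than both its neighbors contributes $(m)_2$ to the weight. A vertex younger than both has $m(m-1)$ choices for its two edges. So the sum of the weights over the choices of triples is
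\[
(uv)^{-1/2}\,\Phi(x_0,\dots,x_k)\prod_{j=1}^{k-1}\frac1{\pi_j},\qquad\text{where }\Phi=\frac m2\prod_{j=1}^{k-1}\gamma(\sigma_j,\sigma_{j+1}).
\]
The function $\Phi$ is invariant under reversal, and $\gamma\asymp1$. Applying~\eqref{eq:integral} to the two parts of the sequence, we see that the integral of $\Phi$ over $\prod_j[0,b_j]$ is of order $\prod_j\lambda b_j$.

Assign to each vertex $a\geq M$ the cell $[x(a),x(a-1))$, whose length is $(1+O(1/M))/a$. The cells of the vertices with $x(a)\leq b_j$ form an interval $[0,b_j^*)$, with $b_j\leq b_j^*\leq b_j+2/M$. On a product of distinct cells, other than those of $u$ and $v$, the function $\Phi$ is constant. Up to a factor $1+O(L/M)$, our total weight is thus $(uv)^{-1/2}$ times the integral of $\Phi$ over these products of cells.

Changing one coordinate changes $\Phi$ by a bounded factor. Under the probability measure proportional to $\Phi$ on $\prod_j[0,b_j^*)$, each coordinate therefore has a bounded conditional density given the others. Hence, with probability $1-O(L^2/M)$, each $x_j$ is at most $b_j$, and the coordinates lie in distinct cells that avoid $u$, $v$ and the given set. Both claims follow.
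\end{proof}

\subsection{The lower bound}

Fix an upper barrier. A vertex is \emph{$R$-slow} if every path of $G_n$ that starts there and has length $j\in\{0,\dots,R\}$ ends at height at most $\ell_j$. It is \emph{slow} if it is $j_n$-slow.

If $o$ is $R$-slow but not slow, take a shortest offending path, of length $j>R$. Only its last vertex can be smaller than $M$. Summing over this vertex in Lemmas~\ref{lem:product} and~\ref{lem:paths}, and using $\EE\sqrt{n/o}\leq2$, we get
\begin{equation}\label{eq:slow}
\PP(o\text{ is $R$-slow but not slow})\leq C\sum_{j>R}P_{j-1}\e^{-\ell_j/2}.
\end{equation}
By~\eqref{eq:upper}, this bound tends to $0$ as $R\to\infty$.

\begin{prop}\label{prop:lower}
For all $s,s'\in\mathbb R$ and $\eps>0$,
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\PP\big(T_R(o)>s,\ T_R(o')>s',\ \dist(o,o')<\lfloor D+s+s'-\eps\rfloor\big)=0.
\]
\end{prop}

\begin{proof}
Let $\theta>0$. By~\eqref{eq:inclusions}, there is an upper barrier $\ell$ with delay $s$ such that $\PP(T>s,\text{ some particle is not kept})\leq\theta$. By Proposition~\ref{prop:local}, Theorem~\ref{thm:tree} and~\eqref{eq:slow},
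\[
\limsup_{R\to\infty}\limsup_{n\to\infty}\PP(T_R(o)>s,\ o\text{ is not slow})\leq\theta.
\]
Choose $\ell'$ in the same way for $s'$, and let $k_*=\lfloor D+s+s'-\eps\rfloor-1$. It remains to show that whp there is no path of length $1\leq k\leq k_*$ from a slow $o$ to an $o'$ that is slow for $\ell'$.

Write $k_*-1=i_*+i_*'$ with both terms equal to $D/2+O(1)$. For each $k$, choose $0\leq i\leq i_*$ and $0\leq i'\leq i_*'$ with $i+i'=k-1$. The path satisfies $x(\pi_j)\leq\ell_j$ for $j\leq i\wedge j_n$, and $x(\pi_{k-j})\leq\ell_j'$ for $j\leq i'\wedge j_n'$. By~\eqref{eq:jn}, only $O(1)$ vertices are left unconstrained, so Lemma~\ref{lem:product}(ii) applies.

Cut the path at these vertices and apply Lemma~\ref{lem:paths} to the pieces. An unconstrained vertex contributes $C\sum_{a\leq n}1/a\leq CL$, which is at most a constant times the corresponding factor of $P_i$ or $P'_{i'}$. So the probability for a given $k$ is at most $CP_iP'_{i'}/n$. These bounds decrease geometrically with $k_*-k$. By~\eqref{eq:middle}, their sum is at most
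\[
CP_{i_*}P'_{i_*'}/n=L^{k_*+1-s-s'-D+o(1)}\leq L^{-\eps+o(1)}.\qedhere
\]
\end{proof}

\subsection{The upper bound}

Fix $\eps\in(0,1/2)$ and lower barriers $\ell,\ell'$ with delays $s,s'$. Put
\[
k=\lfloor D+s+s'+\eps\rfloor,\qquad b_j=\ell_j\wedge\ell'_{k-j}\wedge\bar L\quad(0\leq j\leq k),\qquad\mu=\frac1n\prod_{j=1}^{k-1}\lambda b_j.
\]
By~\eqref{eq:jn}, $19\leq k-j_n-j_n'\leq27$. So $b$ follows $\ell$ up to index $j_n$, equals $\bar L$ for a bounded number of steps, and then follows $\ell'$ backwards. By~\eqref{eq:middle}, $\mu=L^{k+1-s-s'-D+o(1)}$, and hence
\[
L^{\eps/2}\leq\mu\leq L^2.
\]

Fix $u\neq v$ with $x(u)\leq\ell_0$ and $x(v)\leq\ell_0'$, so that $u\asymp v\asymp n$. Let $\cP$ be the set of paths of length $k$ from $u$ to $v$ with $x(\pi_j)\leq b_j$ for all $j$. Its total weight is of order $\mu$. For fixed $R\geq1$, call $\pi,\pi'\in\cP$ \emph{entangled} if one of $\pi_R,\dots,\pi_{k-R}$ lies on $\pi'$, or conversely. Let $\omega_R=\sum_{j\geq R}(\eta_j+\eta_j')$, which tends to $0$ by~\eqref{eq:lower}. All estimates below are uniform in $u$ and $v$.

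\begin{lem}\label{lem:pairs}
The sum of $w(\pi\cup\pi')$ over all $\pi,\pi'\in\cP$ is at most $C\mu^2$. The sum over entangled pairs is at most $(C\omega_R+o(1))\mu^2$.
\end{lem}

\begin{proof}
Define $\bar P_i$ and $\bar\eta_i$ for $0\leq i<k$ like $P_i$ and $\eta_i$, with $b$ in place of $\ell$. Then
\begin{equation}\label{eq:twosided}
\e^{b_i/2}\leq C\bar P_i,\qquad\sum_{R\leq i<k}\bar\eta_i\leq\omega_R+O(1/L).
\end{equation}
For $i\leq j_n$ this follows from~\eqref{eq:lower}. For $i>j_n$, we have $\e^{b_i/2}\leq\e^{\ell_{j_n+1}/2}\leq C\bar P_{j_n+1}$. Since $b_{j_n+1}=b_{j_n+2}=\bar L$, this gives $\bar\eta_i\leq CL^{-1}(2/3)^{i-j_n}$. The same bounds hold for the quantities $\bar P_i'$, $\bar\eta_i'$ defined from the other end.

Cut $\pi'$ at each of its vertices that lies on $\pi$. Each piece is either a triple of $\pi$ or shares no triple with $\pi$. In the second case we call it an \emph{excursion}. If there are $\nu$ excursions, then $w(\pi\cup\pi')$ is at most $C^\nu w(\pi)$ times the product of their weights. Moreover, $\pi'$ is determined by $\pi$ and its ordered list of excursions, because a stretch along $\pi$ is determined by its endpoints.

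If $\nu=0$, then $\pi'=\pi$. These pairs contribute $O(\mu)=o(\mu^2)$.

Let $\nu\geq2$ and fix $\pi$. There are at most $(k+1)^{4\nu}$ choices for the endpoints of the excursions and their indices in $\pi'$. By Lemma~\ref{lem:paths}, the excursions from $\pi'_i=a$ to $\pi'_j=a'$ have total weight at most $C(aa')^{-1/2}\prod_{i<t<j}\lambda b_t$. At the start of the first excursion, \eqref{eq:twosided} gives $a^{-1/2}\leq Cn^{-1/2}\bar P_i$. At the end of the last one, it gives $(a')^{-1/2}\leq Cn^{-1/2}\bar P'_{k-j}$. The other $2\nu-2$ endpoints are at least $M$. No factor $\lambda b_t$ is used twice, so these pairs contribute at most
\[
C\mu\sum_{\nu\geq2}(CL^4)^\nu M^{1-\nu}\mu=o(\mu^2).
\]

Let $\nu=1$. Then $\pi'$ agrees with $\pi$ up to an index $i$ and from an index $j>i$ onwards, and the two have no other common vertex. Apply Lemma~\ref{lem:paths} to the two common pieces and the two separate ones. If $i>0$, three pieces meet at $a=\pi_i$, and the part of the sum to the left of and including $a$ is at most
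\[
Cu^{-1/2}\bar P_{i-1}\sum_{a:\,x(a)\leq b_i}a^{-3/2}\leq Cn^{-1}\bar P_{i-1}\e^{b_i/2}=Cn^{-1}\bar P_i^2\,\bar\eta_i.
\]
If $i=0$, the corresponding factor is $1/u$, which obeys the same final bound. The other end is symmetric, and the separate pieces give $\prod_{i<t<j}(\lambda b_t)^2$. So the pairs with given $(i,j)$ contribute at most $C\mu^2\bar\eta_i\bar\eta'_{k-j}$. They are entangled only if $i\geq R$ or $k-j\geq R$. We conclude by~\eqref{eq:twosided}.
\end{proof}

We now show that the number of paths is essentially decided near the two ends. For $\pi\in\cP$, let $\alpha(\pi)$ consist of its first $R$ and last $R$ triples. Call the rest its \emph{core}. The ratio $\rho(\pi)=w(\pi)/w(\alpha(\pi))$ lies between one and four times the weight of the core. Set
\[
X=\sum_{\pi\in\cP}\mathbf 1_{\pi\subset G_n},\qquad\widetilde X=\sum_{\pi\in\cP}\rho(\pi)\,\mathbf 1_{\alpha(\pi)\subset G_n}.
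\]
Let $\alpha$ be the union of two vertex-disjoint paths of length $R$, from $u$ to $a$ below $\ell$ and from $v$ to $a'$ below $\ell'$. Then
\begin{equation}\label{eq:complete}
\sum_{\pi\in\cP:\ \alpha(\pi)=\alpha}\rho(\pi)\asymp\mu\,\frac{\e^{x(a)/2}}{P_R}\,\frac{\e^{x(a')/2}}{P'_R}.
\end{equation}
This is Lemma~\ref{lem:paths} applied to the core. Avoiding the vertices of $\alpha$ costs a factor $1-o(1)$, and admissibility at $a$ and $a'$ retains at least a quarter of the weight.

\begin{lem}\label{lem:L2}
We have $\EE[(X-\widetilde X)^2]\leq(C\omega_R+o(1))\mu^2$.
\end{lem}

\begin{proof}
Write $\alpha,\rho$ and $\alpha',\rho'$ for the objects attached to $\pi$ and $\pi'$, and $\PP(H)$ for $\PP(H\subset G_n)$. The expectation is the sum over $\pi,\pi'\in\cP$ of
\begin{equation}\label{eq:four}
\PP(\pi\cup\pi')-\rho'\,\PP(\pi\cup\alpha')-\rho\,\PP(\alpha\cup\pi')+\rho\rho'\,\PP(\alpha\cup\alpha').
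\end{equation}
If the pair is not entangled, each core is vertex-disjoint from the other path. Then either none of the four sets is admissible, or all are. In the second case, Lemma~\ref{lem:product}(i) shows that each of the four terms equals $(1+O(L^2/M))w(\pi\cup\pi')$, up to its sign. By Lemma~\ref{lem:pairs}, these pairs contribute $o(\mu^2)$.

For an entangled pair, \eqref{eq:four} is at most $2w(\pi\cup\pi')+2\widetilde w$, where $\widetilde w=\rho\rho'w(\alpha\cup\alpha')$. Call a pair \emph{separated} if no interior vertex of either core lies on the other path. For such a pair, the two cores and $\alpha\cup\alpha'$ are disjoint sets of triples, so $\widetilde w\leq16\,w(\pi\cup\pi')$. For fixed $\alpha$ and $\alpha'$, the pairs that are not separated carry a fraction $O(L^2/M)$ of the sum of $\widetilde w$, by~\eqref{eq:complete} and the last claim of Lemma~\ref{lem:paths}. Hence
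\[
\sum_{\text{entangled}}\widetilde w\leq16\sum_{\text{entangled}}w(\pi\cup\pi')+o(1)\sum_{\text{separated}}w(\pi\cup\pi'),
\]
and Lemma~\ref{lem:pairs} completes the proof.
\end{proof}

\begin{prop}\label{prop:upper}
For all $s,s'\in\mathbb R$ and $\eps\in(0,1/2)$,
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\PP\big(T_R(o)<s,\ T_R(o')<s',\ \dist(o,o')>\lfloor D+s+s'+\eps\rfloor\big)=0.
\]
\end{prop}

\begin{proof}
Let $\theta>0$. By~\eqref{eq:inclusions}, there are a lower barrier $\ell$ with delay $s$ and a number $\beta>0$ such that $\PP(T<s,\ \inf_j\bar Z_j/P_j\leq\beta)\leq\theta$. Choose $\ell'$ in the same way for $s'$, decreasing $\beta$ if needed.

Let $\bar Z_R(u)$ be the sum of $\e^{x(\pi_R)/2}$ over the paths of $G_n$ of length $R$ that start from $u$ and stay below $\ell$. Heights in the tree have no atoms, so Proposition~\ref{prop:local} and Theorem~\ref{thm:tree} give
\[
\limsup_{R\to\infty}\limsup_{n\to\infty}\PP\big(T_R(o)<s,\ \bar Z_R(o)\leq\beta P_R\big)\leq\theta,
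\]
and likewise for $o'$. The balls of radius $R$ around $o$ and $o'$ are disjoint whp.

Take $(u,v)=(o,o')$. If the two balls are disjoint, $\bar Z_R(u)>\beta P_R$ and $\bar Z'_R(v)>\beta P'_R$, then $\widetilde X\geq c\beta^2\mu$ by~\eqref{eq:complete}. If also $\dist(u,v)>k$, then $X=0$. By Lemma~\ref{lem:L2}, all this happens with probability at most $C\beta^{-4}\omega_R+o(1)$. Let $n\to\infty$, then $R\to\infty$, then $\theta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typical}]
Apply Propositions~\ref{prop:lower} and~\ref{prop:upper} to all $s,s'$ in a large finite part of $\eps\mathbb Z$. Since $T$ is finite, the inequalities
\[
\lfloor D+T_R(o)+T_R(o')-3\eps\rfloor\leq\dist(o,o')\leq\lfloor D+T_R(o)+T_R(o')+3\eps\rfloor
\]
hold with probability tending to $1$ as $n\to\infty$ and then $R\to\infty$. In the same limit, $T_R(o)+T_R(o')$ converges in law to $T+T'$, which has no atom. So the probability that the two bounds differ is asymptotically at most $\sup_t\PP(t+T+T'\in\mathbb Z+[-4\eps,4\eps])$. This tends to $0$ with $\eps$, which proves~\eqref{eq:main}.

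By Proposition~\ref{prop:local}, the empirical law of the integers $N_R(v)$ converges in total variation, in probability, to the law of $N_R$. As $R\to\infty$, the distribution function of the sum of two independent copies of $T_R$ converges uniformly to that of $T+T'$. Together with~\eqref{eq:main} and Markov's inequality, this gives~\eqref{eq:law}.
\end{proof}

\section{Application to the diameter}\label{sec:diam}

We prove Theorem~\ref{thm:diam} by conditioning on $\cE$. Let $n_0=\lfloor n/2\rfloor$, and define a probability measure on $[n]$ by
\[
p(u)=\psi_u\prod_{u<t\leq n}(1-\psi_t).
\]
By~\eqref{eq:urn}, an edge of $v$ goes to $u<v$ with a conditional probability that is proportional to $p(u)$ and lies in $[p(u),\psi_u]$.

\begin{lem}\label{lem:env}
The following hold whp.
\begin{enumerate}[(a)]
\item $\psi_u\leq L^2/u$ for all $u\leq n$.
\item $\prod_{u<t\leq v}(1-\psi_t)=(1+o(1))\sqrt{u/v}$, uniformly in $L\leq u\leq v\leq n$.
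\item $p(u)\geq n^{-9/10}$ for all $u\leq n^{1/10}$.
\item $p(S)\geq c$ for every $S\subset[n]$ with $|S|\geq n/10$.
\end{enumerate}
\end{lem}

\begin{proof}
For $u\geq2$ we have $mu/2\leq a_{u,i}\leq2mu$, so (a) is a union bound. The $\xi_t$ are independent, with mean $1/(2t)+O(t^{-2})$ and variance $O(t^{-2})$. Kolmogorov's inequality gives (b), and also $\prod_{2\leq t\leq n}(1-\psi_t)\geq n^{-1/2}/L$ whp. Next, $\PP(\psi_u\leq z)\leq Cuz$. So whp $\psi_u\geq n^{-3/10}$ for all $u\leq n^{1/10}$, which gives (c). For small $c'$, the same bound and the law of large numbers show that whp all but $n/20$ vertices satisfy $u\geq L$ and $u\psi_u\geq c'$. By (b), these vertices have $p(u)\geq c'/(2n)$, which gives (d).
\end{proof}

In the rest of this section, conditional estimates given $\cE$ are made on this event.

\subsection*{Every vertex reaches a large set quickly}

Call $u$ \emph{heavy} if $u\leq n_0$ and $p(u)\geq1/(50n)$. We claim that an edge of any $v>n^{1/10}$ has a heavy target with probability at least $1/2$. By (a) and (b), its target lies in $[L,v/2]$ with probability $2^{-1/2}+o(1)$. A vertex $u$ of this interval is heavy as soon as $u\psi_u\geq1/25$. The others are hit with total probability at most $\sum_{u\leq v}\frac2{25u}\sqrt{u/v}\leq4/25$. The claim follows.

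Let $B$ be a large constant and $r=\lceil\log_m(BL)\rceil+41$. Starting from a vertex $u$, reveal edges one at a time in breadth-first order, always from a vertex to its targets, down to depth $r$. Stop early if a vertex of index at most $n^{1/10}$ is discovered, possibly $u$ itself. Fewer than $L^2$ edges are revealed. Let $S_u$ be the set of discovered vertices in $[n_0]$.

Let $\Omega_n$ be the event that no vertex $v>n^{1/10}$ has $m$ loops. By (a), it fails with probability at most $\sum_{v>n^{1/10}}(L^2/v)^2=o(1)$. We show that
\begin{equation}\label{eq:mass}
\PP\Big(\Omega_n,\ p(S_u)<\frac{BL}{400n}\ \Big|\ \cE\Big)\leq n^{-3}.
\end{equation}

If the exploration stops early, then $p(S_u)$ is large by (c). Call a revealed edge a \emph{collision} if its target was already discovered. By (a), each step is a collision with conditional probability at most $L^4n^{-1/10}$. So there are fewer than $40$ collisions, except with probability $o(n^{-3})$.

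Suppose that this is the case, that $\Omega_n$ holds, and that there is no early stop. Let $d_j$ be the number of vertices discovered within depth $j$. The oldest of them has an older target, so $d_j\geq j+1$. Also $d_{j+1}\geq md_j-40$, and hence $d_{j+1}-40\geq m(d_j-40)$. Thus $d_r>m^{r-40}$, and at least $\lceil BL\rceil$ edges are revealed. By the Azuma--Hoeffding inequality, the probability that this many are revealed and that fewer than a quarter of the first $\lceil BL\rceil$ have heavy targets is at most $\e^{-BL/8}$. Otherwise $S_u$ contains at least $BL/4-40$ heavy vertices. This proves~\eqref{eq:mass} for $B\geq32$.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:diam}]
Call two vertices of $[n_0]$ \emph{partners} if their distance in $G_{n_0}$ is at most $D+C_1$. By~\eqref{eq:law}, we can choose $C_1$ so that whp at least half of the ordered pairs are partners. The set $Q$ of vertices with at least $n_0/4$ partners then has size at least $n_0/4$.

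Fix $u,u'\in[n]$. Reveal the two explorations and $G_{n_0}$. Suppose that $|Q|\geq n_0/4$ and that $p(S_u)$ and $p(S_{u'})$ are at least $BL/(400n)$. Split the undiscovered vertices of $(n_0,n]$ into two groups of size at least $n/5$. Their edges are still independent, with laws~\eqref{eq:urn}.

A vertex of the first group sends its first edge to $S_u$ and its second edge to $Q$ with probability at least $p(S_u)p(Q)\geq cBL/n$, by (d). If $B$ is large, some vertex does so except with probability $n^{-3}$. Let $a\in Q$ be the vertex reached. In the same way, except with probability $n^{-3}$, some vertex of the second group joins $S_{u'}$ to a partner of $a$. Then
\[
\dist(u,u')\leq D+C_1+2r+4=D+2\log_mL+O(1).
\]
By~\eqref{eq:mass} and a union bound, this holds whp for all pairs.
\end{proof}

\subsection*{Pendant trees}

We now take $r=\lfloor\log_m(\beta L)\rfloor$ and $K=m^r$, where $\beta\in(0,1)$ is a small constant. Let $J$ be the set of vertices in $(n/4,n_0]$. Choose disjoint intervals $I_0,\dots,I_{r-1}\subset(n_0,n]$, listed from youngest to oldest, with $|I_j|=\lfloor2^{j-r-1}n\rfloor$. Call $u$ \emph{regular} if $1\leq n\psi_u\leq2$. Since $2^r\leq L$, whp each $I_j$ contains at least $c|I_j|$ regular vertices, and we assume this as well.

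A \emph{pattern} $\tau$ is a complete ordered $m$-ary tree with levels $0,\dots,r-1$, whose nodes are distinct regular vertices, those of level $j$ lying in $I_j$. It has $|\tau|\leq K$ vertices. It is \emph{pendant} in $G_n$ if:
\begin{itemize}
\item for each vertex above level $r-1$, its $i$th edge goes to its $i$th child;
\item the $K$ edges of the vertices of level $r-1$, called \emph{bottom edges}, go to $J$;
\item no other edge has its target in $\tau$.
\end{itemize}

\begin{lem}\label{lem:pendant}
If $\beta$ is small enough, then whp there are at least $n^{1/10}$ pendant patterns. Distinct pendant patterns are vertex-disjoint.
\end{lem}

\begin{proof}
A vertex of a pendant pattern determines its parent, hence the root, and the root determines the pattern. This proves the second claim.

Since $\sum_{j<r}m^j(r-j)=O(K)$, the number of patterns is at least
\[
\prod_{j<r}(c2^{j-r}n)^{m^j}\geq n^{|\tau|}\e^{-CK}.
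\]
Given $\cE$, each of the $|\tau|-1$ tree edges is present with probability at least $c/n$. Each bottom edge goes to $J$ with probability at least $p(J)\geq c$. Every other edge hits $\tau$ with probability at most $2K/n$. So the conditional mean number of pendant patterns is at least $n\e^{-CK}\geq\sqrt n$, for small $\beta$.

Let $\tau,\tau'$ be disjoint. An edge from outside both that hits them with probabilities $q$ and $q'$ avoids both with probability $1-q-q'\leq(1-q)(1-q')$. The two patterns own at most $2mK$ edges. Hence the probability that both are pendant is at most $1+O(K^2/n)$ times the product of the two probabilities. Chebyshev's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:diam}]
By~\eqref{eq:inclusions}, we can fix an upper barrier that keeps the whole Pólya point tree with probability at least $0.95$. By Proposition~\ref{prop:local}, and by~\eqref{eq:slow} with $R$ arbitrarily large, whp all but $n/10$ vertices of $G_n$ are slow.

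Call $(u,v)$ \emph{near} if $u=v$ or $G_n$ contains a path from $u$ to $v$ of length at most $j_n$ with $x(\pi_j)\leq\ell_j$ for all $j$. Call it \emph{linked} if $u=v$ or $G_n$ contains a path from $u$ to $v$ of some length $k\leq2j_n$ with $x(\pi_j)\leq\ell_{j\wedge(k-j)}$ for all $j$. By Lemmas~\ref{lem:product} and~\ref{lem:paths}, the mean numbers of near and linked pairs are at most $CnP_{j_n}$ and $CnP_{j_n}^2$. Moreover, $P_{j_n}^2\leq Cn/M$ by~\eqref{eq:upper}. So whp there are at most $n^{3/2}$ near pairs and at most $n^2L^{-19}$ linked pairs.

Condition on $\cE$. For each edge of a vertex in $(n_0,n]$, reveal whether its target lies in $J$, and reveal the target if it does not. This determines the pendant patterns. Select the first $\lceil n^{1/10}\rceil$ of them in some fixed order. Let $G^-$ be $G_n$ without their bottom edges, and reveal $G^-$. The targets of the deleted edges, which we call \emph{anchors}, are then i.i.d.\ with law $p(\cdot\mid J)$. By (a) and (d), this law gives mass at most $CL^2/n$ to each vertex.

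From now on, slow, near and linked refer to $G^-$. Deleting edges only improves the three counting bounds above. As there are at most $2Ln^{1/10}$ anchors, the probability that the anchors of two distinct deleted edges form a near pair is at most $CL^6n^{1/5-1/2}=o(1)$.

At least $n/10$ vertices of $J$ are slow, so by (d) an anchor is slow with probability at least $c$. All anchors of a given pattern are therefore slow with probability at least $c^K\geq n^{-1/20}$, if $\beta$ is small. So whp two selected patterns have only slow anchors. Let $\tau,\tau'$ be the first two. Given which patterns have this property, the anchors of $\tau$ and $\tau'$ are i.i.d., with a law still bounded by $CL^2/n$. An anchor of $\tau$ is thus linked to one of $\tau'$ with probability at most $CK^2L^{4-19}=o(1)$.

Consider a geodesic of $G_n$ from the root of $\tau$ to that of $\tau'$. It takes at least $r$ steps to leave $\tau$ for the last time, arriving at an anchor $a$. It next enters $\tau'$ from an anchor $a'$, and from there it needs at least $r$ more steps.

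Suppose first that the part from $a$ to $a'$ lies in $G^-$. Since $a$ and $a'$ are slow and not linked, it has length greater than $2j_n$. Otherwise, it begins with a path of $G^-$ from $a$ to the anchor of another deleted edge, and it ends with a separate path of $G^-$ from such an anchor to $a'$. Since $a$ and $a'$ are slow and no two anchors are near, each of these paths has length greater than $j_n$. In both cases, by~\eqref{eq:jn},
\[
\diam(G_n)\geq2j_n+2r=D+2\log_mL-O(1).\qedhere
\]
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:product}}

Let $t\geq2$, and let $p,q\geq0$ be integers. Since $a_{t,i}=2mt+O(1)$, and since a sum of $m$ standard exponential variables has $p$th moment $(m)_p$,
\begin{align}
\EE\big[\xi_t^p\e^{-q\xi_t}\big]&=\prod_{i=1}^m\frac{a_{t,i}}{a_{t,i}+q}\ \EE\Big[\Big(\sum_{i=1}^m\frac{E_{t,i}}{a_{t,i}+q}\Big)^p\Big]\notag\\
&=\frac{(m)_p}{(2mt)^p}\exp\Big(-\frac q{2t}+O\Big(\frac{q^2}{t^2}+\frac{p(1+q)}t\Big)\Big).\label{eq:moment}
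\end{align}
Let $p_t$, $q_t$ and $r_t$ count the triples $(v,i,u)\in H$ with $u=t$, $u<t<v$ and $v=t$, respectively. Then
\begin{equation}\label{eq:sumq}
\sum_t\frac{q_t}{2t}=\sum_{(v,i,u)\in H}\Big(\frac12\log\frac vu+O\Big(\frac1u\Big)\Big).
\end{equation}

In case (i), \eqref{eq:urn} and the inequalities $\xi_t\e^{-\xi_t}\leq\psi_t\leq\xi_t$ give
\[
\prod_{t\geq2}\xi_t^{p_t}\e^{-(q_t+p_t+r_t)\xi_t}\leq\PP(H\subset G_n\mid\cE)\leq\prod_{t\geq2}\xi_t^{p_t}\e^{-q_t\xi_t}.
\]
Take expectations, using independence, \eqref{eq:moment} and~\eqref{eq:sumq}. On both sides the main terms multiply to $w(H)$. All three counts vanish for $t<M$, while $q_t\leq2L$ and $\sum_t(p_t+r_t)\leq4L$. So the errors in the exponent add up to $O(L^2/M)$.

In case (ii), the upper bound on $\PP(H\subset G_n\mid\cE)$ still holds. For $t<M$ we have $q_t\leq b$, and $\sum_{t<M}p_t\leq b$. These indices add $O_b(1)$ to the errors in~\eqref{eq:moment} and~\eqref{eq:sumq}. Vertex $1$ contributes the factor $1$ instead of $(m)_{p_1}(2m)^{-p_1}\geq2^{-b}$. This proves the lemma.\qed

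\end{document}
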